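\documentclass[12pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.2in]{geometry}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\prob}{\mathbf P}
\newcommand{\Q}{\mathbf Q}
\newcommand{\A}{\mathcal A}
\newcommand{\En}{\mathcal E}
\newcommand{\Gr}{\mathbf g}
\newcommand{\eps}{\varepsilon}
\newcommand{\lra}{\leftrightarrow}
\newcommand{\Reff}{R_{\mathrm{eff}}}
\newcommand{\deff}{\deg_{\mathrm{eff}}}
\newcommand{\Top}{\operatorname{top}}


\begin{document}
\title[Recurrence without degree assumptions]{Recurrence of planar graph limits\\ without degree assumptions}
\author{Claude}
\date{Autonomous unpublished manuscript}

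\begin{abstract}
We give a necessary and sufficient condition for the recurrence of a distributional limit of finite planar graphs, with no assumption on the degrees. It has two consequences. First, in the recurrence theorem of Gurel-Gurevich and Nachmias, and in its sharp form due to Lee, the degree of the root can be replaced by an \emph{effective degree}, which is never larger and can be exponentially smaller. Second, the limit is recurrent if and only if the resistances from its vertices to infinity are bounded away from zero. The results hold for arbitrary conductances and for every excluded minor.
\end{abstract}

\maketitle

\section{Introduction}

A \emph{distributional limit} of finite graphs is a random rooted graph $(U,\rho)$ that records how these graphs look near a randomly chosen vertex (see Section \ref{sec-limits}). Benjamini and Schramm \cite{BS} introduced this notion and showed that $U$ is almost surely recurrent when the graphs are planar and have uniformly bounded degrees. Gurel-Gurevich and Nachmias \cite{GN} showed that it is enough for the degree of $\rho$ to have an exponential tail, which covers the uniform infinite planar triangulation of \cite{AS}. Lee \cite{Lee} then found the optimal condition on this tail, an integral test, and extended the result to graphs that exclude a fixed minor.

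The law of the degree does not decide recurrence, however, and these theorems say nothing when its tail is, for instance, polynomial. In this paper we find a condition that is both necessary and sufficient. We begin with two of its consequences.

Call $(U,\rho)$ a \emph{minor-free limit} if, for some $h$, it is a distributional limit of finite networks with no $K_h$ minor. Planar networks are covered by $h=5$. The edges may carry arbitrary positive conductances, and no moment is assumed to be finite. Define the \emph{effective degree} of a vertex $v$ by
\begin{equation}\label{deff}
\deff(v)=\inf_{B}\ \frac{\log_2(2|B|)}{\Reff(v\lra U\setminus B)}\,,
\end{equation}
where $B$ ranges over the finite sets of vertices containing $v$.

\begin{theorem}\label{thm-degree}
Let $(U,\rho)$ be a minor-free limit. If $\deff(\rho)$ has an exponential tail, or more generally if
\begin{equation}\label{test}
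\sum_{s=1}^\infty\frac1{s^2}\,\log\frac1{\prob(\deff(\rho)\ge s)}=\infty\,,
\end{equation}
then $U$ is almost surely recurrent.
\end{theorem}

With unit conductances, the choice $B=\{v\}$ gives $\deff(v)\le\deg(v)$. We therefore recover the main theorem of \cite{GN}, as well as Lee's test for minor-free limits (see Remark \ref{rem-lee}). The two degrees can be far apart. Contracting an $L\times L$ box of $\Z^2$ creates a vertex of degree $4L$, and taking for $B$ the concentric box of side $3L$ shows that its effective degree is $O(\log L)$. So if well separated boxes of random sizes are contracted, a polynomial tail for the degree becomes an exponential tail for the effective degree.

The second consequence involves no tail at all.

\begin{theorem}\label{thm-dichotomy}
Let $(U,\rho)$ be a minor-free limit. Then almost surely
$$\inf_{v\in U}\Reff(v\lra\infty)\in\{0,\infty\}\,.$$
That is, $U$ is recurrent if and only if the resistances from its vertices to infinity are bounded away from zero.
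\end{theorem}

Thus, to prove recurrence it suffices to surround each vertex by one finite set, of any size, out of which the resistance is at least a fixed constant. The theorem of \cite{BS} is the case in which these sets are singletons.

\begin{corollary}\label{cor-lattice}
Put positive conductances with any translation invariant law on the edges of $\Z^2$. Almost surely, the network is recurrent if and only if $\inf_x\Reff(x\lra\infty)>0$.
\end{corollary}

The condition behind both theorems is modelled on the standard transient example, the canopy tree (the limit of large binary trees) with edges that conduct better and better away from the leaves \cite[Section 1.3]{GN}. Suppose that its edges between heights $j$ and $j+1$ have resistance $\lambda_j$. The tree is transient exactly when $\sum\lambda_j<\infty$. The vertices at height $k$ have density $2^{-k}$, and from such a vertex the resistance out of the subtree of height $m\ge k$, which has about $2^m$ vertices, is $\lambda_k+\dots+\lambda_m$.

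A \emph{profile} is a non-increasing summable sequence $\lambda=(\lambda_j)_{j\ge1}$ of positive numbers. We say that a vertex $w$ is a \emph{$(\lambda,k)$-hub} if every finite set $B$ containing $w$ satisfies
\begin{equation}\label{hub}
\Reff(w\lra B^c)\le\sum_{j=k}^{k+\lfloor\log_2|B|\rfloor}\lambda_j\,.
\end{equation}
Our main result says that every transient limit has vertices that are as numerous, and as well connected, as the high vertices of a transient canopy tree.

\begin{theorem}\label{thm-hubs}
A minor-free limit $(U,\rho)$ is transient with positive probability if and only if there is a profile $\lambda$ such that
$$\prob\big(\rho\text{ is a }(\lambda,k)\text{-hub}\big)\ge2^{-k}\qquad\text{for all large }k\,.$$
\end{theorem}

A quantitative version for finite networks is given in Theorem \ref{thm-finite}.

\subsection{Distributional limits of networks}\label{sec-limits}
A network is a locally finite graph, possibly with loops and parallel edges, with a conductance $c_e\in(0,\infty)$ on each edge. The degree of a vertex is the number of edges incident to it. Two connected rooted networks are close if there is an isomorphism between large balls around their roots under which the conductances are close; see \cite{AL}. Let $G_n$ be finite networks and let $\rho_n$ be a vertex of $G_n$ chosen with probability proportional to its degree. We call $(U,\rho)$ the distributional limit of $G_n$ if the component of $\rho_n$, rooted at $\rho_n$, converges to it in law. We do not require $G_n$ to be connected. Random $G_n$ are therefore no more general than deterministic ones, since a mixture can be approximated by a disjoint union, and we take $G_n$ to be deterministic.

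This choice of root is the one used in the proof of \cite{GN}. One can also choose $\rho_n$ uniformly, in which case we speak of a \emph{uniformly rooted} limit. For such limits Theorem \ref{thm-dichotomy} holds as stated, Theorem \ref{thm-hubs} holds with ``$\rho$ or one of its neighbors'' in place of $\rho$, and Theorem \ref{thm-degree} holds for the maximum of $\deff$ over $\rho$ and its neighbors. The proofs in Section \ref{sec-main} cover both settings.

A uniformly rooted limit satisfies the mass transport principle \cite{BS,AL}: for every non-negative measurable $F$ we have $\E\sum_vF(U,\rho,v)=\E\sum_vF(U,v,\rho)$. In particular, a property that holds almost surely at the root holds almost surely at every vertex.

\subsection{Earlier methods and the present one}
The proofs in \cite{BS,GN} rest on circle packing and the proof in \cite{Lee} on conformal metrics. Benjamini \cite{B} has recently given a spectral proof of the theorem of \cite{GN}. All of these construct functions of small energy, and the degrees enter when that energy is estimated.

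We work with flows instead. If $U$ is transient, then many vertices of $G_n$ send a unit current of bounded energy to a sparse set. We stop these currents where $N$ of them meet, and join them in pairs. By Hardy's inequality, the normalized energies of the resulting systems of paths are summable over $N=2,4,8,\dots$. Since a minor is excluded, the paths must cross. The crossing points define a measure that obeys a two-dimensional isoperimetric inequality, because two paths that cross inside a set must typically both leave it. We then show that a typical vertex for this measure is a hub.

Several ingredients are borrowed. Sampling paths from a flow and counting their crossings is the method of Biswal, Lee and Rao \cite{BLR} and of Kelner, Lee, Price and Teng \cite{KLPT}. The use of a subdivided clique in Lemma \ref{lem-minor} follows Korhonen and Lokshtanov \cite{KL}. Bounding resistance by isoperimetry along the level sets of a voltage is classical; see \cite{BK,LMS}. Lemma \ref{lem-maximal} is a form of Hopf's maximal inequality, and the function $u$ in its proof is the odometer of a divisible sandpile \cite{LeP}.

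\subsection{Sharpness}
Lee \cite{Lee} showed that the integral test is optimal already for the ordinary degree. We check here that the logarithm in \eqref{deff} and the hypothesis of Theorem \ref{thm-dichotomy} are optimal as well.

Let $\delta_i\in[2^{-i},1]$, $i\ge0$, be summable, and put $d_j=\lceil2^i/\delta_i\rceil$ for $2^i\le j<2^{i+1}$. In a finite binary tree with its leaves at height $1$, replace each edge between heights $j$ and $j+1$ by $d_j$ parallel edges. Since $d_j\le j^2$, these planar graphs have a distributional limit, in which the root has height greater than $j$ with probability at most $C2^{-j/2}$. The resistance from a vertex at height $2^i$ to its ancestor at height $2^{i+1}$ lies in $[\delta_i/2,\delta_i]$, so the limit is transient.

If $v$ has height at most $2^i$, then $\Reff(v\lra\infty)\ge\frac12\sum_{l\ge i}\delta_l$. These sums may tend to zero as slowly as we like, so $\prob(\Reff(\rho\lra\infty)<1/m)$ may decay faster than any prescribed positive sequence. Hence the uniform bound in Theorem \ref{thm-dichotomy} cannot be relaxed to any tail bound.

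Next, multiply the numerator in \eqref{deff} by $\eta(|B|)$, where $\eta$ is positive and tends to zero. For $v$ of height at most $2^i$, let $B$ be the subtree of height $2^{i+1}-1$ that contains $v$, and put $\eta_i=\eta(|B|)$. The modified effective degree of $v$ is at most $2^{i+2}\eta_i/\delta_i$. Choose $(\delta_i)$ so that $\delta_i\ge\eta_i$ infinitely often. For each large such $i$, the terms with $2^{i+2}<s\le2^{i+3}$ contribute at least a fixed positive constant to \eqref{test}. So Theorem \ref{thm-degree} fails for every weight that is $o(\log|B|)$.

\section{Preliminaries on electric networks and graph minors}\label{sec-prelim}

In Sections \ref{sec-prelim}--\ref{sec-hubs}, $G=(V,E)$ is a finite network. Deleting loops and merging parallel edges changes neither resistances nor distances, so we assume that $G$ is simple. For $S\subset V$ we write $\partial S$ for the set of edges with exactly one endpoint in $S$, and $\overline S$ for the set of vertices at distance at most $1$ from $S$.

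\subsection{Electric networks}
The facts recalled here can be found in \cite[Chapters 2 and 3]{LP}. For functions $f,g$ on $V$ and a function $p$ on $E$, put
$$\En(f,g)=\sum_{xy\in E}c_{xy}\big(f(x)-f(y)\big)\big(g(x)-g(y)\big),\qquad\En(p)=\sum_{e\in E}c_e^{-1}p(e)^2\,.$$
Also put $\En(f)=\En(f,f)$, $\Delta f(x)=\sum_yc_{xy}(f(y)-f(x))$ and $p(\partial S)=\sum_{e\in\partial S}p(e)$. By the Dirichlet principle, for $\emptyset\ne A\subset B$,
\begin{equation}\label{dirichlet}
\Reff(A\lra B^c)^{-1}=\min\big\{\En(f):f\ge1\text{ on }A,\ f=0\text{ off }B\big\}\,.
\end{equation}
The quantity $\Reff(v\lra B^c)$ does not change when $B$ is replaced by the component of $v$ in $B$. In any connected network, $\Reff(v\lra\infty)$ is its supremum over finite $B$, and the network is transient exactly when this supremum is finite.

Suppose that $Y\subset V$ meets every component of $G$. The Green function of the network random walk killed on $Y$ is the symmetric function
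\begin{equation}\label{green}
\Gr_Y(x,y)=\prob_x(\text{the walk hits }y\text{ before }Y)\,\Reff(y\lra Y)\,,
\end{equation}
which is zero if $x$ or $y$ lies in $Y$. It equals the expected number of visits to $y$ before hitting $Y$, divided by the total conductance at $y$. If $f$ vanishes on $Y$, then $\En(f,\Gr_Y(\cdot,y))=f(y)$. Consequently, for every function $\omega$ on $V$,
\begin{equation}\label{variational}
\langle\omega,\Gr_Y\omega\rangle=\max\big\{\langle\omega,f\rangle^2:\En(f)\le1,\ f=0\text{ on }Y\big\}\,,
\end{equation}
where $\langle\cdot,\cdot\rangle$ is the standard inner product.

\begin{lemma}\label{lem-maximal}
Let $\mu,\nu$ be measures on $V$ and let $\beta>0$. There is a set $D\subset V$ with $\nu(D)\le\mu(V)/\beta$ and the following property. If $w\notin D$, and $f\ge0$ is supported in the component of $w$ and satisfies $\Delta f\ge0$ on $V\setminus\{w\}$, then $\langle f,\mu\rangle\le\beta\langle f,\nu\rangle$.
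\end{lemma}

\begin{proof}
By treating the components separately we may assume that $G$ is connected. If $\mu(V)\ge\beta\nu(V)$, take $D=V$. Otherwise the functional $\frac12\En(u)+\langle u,\beta\nu-\mu\rangle$ tends to infinity as $u\ge0$ tends to infinity, so it has a minimizer $u$ among non-negative functions. Let $D=\{u>0\}$. Minimality gives $\beta\nu-\mu\ge\Delta u$, with equality on $D$. Hence $\beta\nu(D)-\mu(D)=\sum_{x\in D}\Delta u(x)\le0$. For $w$ and $f$ as in the statement, $u(w)=0$, and so
$$\langle f,\beta\nu-\mu\rangle\ge\langle f,\Delta u\rangle=\langle\Delta f,u\rangle\ge0\,,$$
as required.
\end{proof}

\subsection{Graph minors}
The excluded minor is used only through the next lemma. We need Mader's theorem \cite{M}: for each $m$ there is a $d$ such that every simple graph $H$ with more than $d|V(H)|$ edges contains a subdivision of $K_m$.

\begin{lemma}\label{lem-minor}
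For each $h\ge2$ there is $d_h\ge1$ with the following property. Suppose that $G$ has no $K_h$ minor and that $H$ is a simple graph with $V(H)\subset V$. Suppose that each edge $xy$ of $H$ is assigned a walk in $G$ joining $x$ and $y$, and that edges with no common endpoint are assigned vertex-disjoint walks. Then $|E(H)|\le d_h|V(H)|$.
\end{lemma}

\begin{proof}
Let $d_h$ be Mader's constant for $m=h^2$. If the conclusion fails, then $H$ contains a subdivision of $K_{h^2}$. It therefore contains a subdivision of $K_h$, with branch vertices $v_1,\dots,v_h$, in which each path $P_{ij}$ from $v_i$ to $v_j$ has at least three edges. Let $C_i$ be the union of the walks assigned to the $h-1$ edges of this subdivision at $v_i$. Let $M_{ij}$ be the union of the walks assigned to the edges of $P_{ij}$ other than the first and the last.

All these sets are connected. The sets $C_i$ are pairwise disjoint, the sets $M_{ij}$ are pairwise disjoint, and $M_{ij}$ meets $C_l$ exactly when $l\in\{i,j\}$. So $M_{ij}$ contains a path from $C_i$ to $C_j$ whose inner vertices avoid $\bigcup_lC_l$. This gives a $K_h$ minor of $G$, a contradiction.
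\end{proof}

\section{Resistance bounds in finite networks}

We prove two upper bounds on resistance, valid in every finite network. The first will be used near a hub and the second far from it.

\subsection{Isoperimetry and resistance}
In the next lemma the boundary of a set is measured by edge weights $p$, which are tied to the conductances only through their total energy.

\begin{lemma}\label{lem-iso}
Let $p:E\to[0,\infty)$, let $\nu$ be a non-zero measure on $V$, and let $\beta>0$ satisfy $\beta\ge8\En(p)/\nu(V)$. There is a set $W_0$ with $\nu(W_0)\ge\nu(V)/2$ and the following property. Suppose that $w\in W_0$, $\nu(w)\ge1$, $B\ni w$ and $N\ge1$, and that
\begin{equation}\label{iso}
\nu(S)\le\min\big\{p(\partial S)^2,\ Np(\partial S)\big\}\qquad\text{whenever }w\in S\subset B\,.
\end{equation}
Then $\Reff(w\lra B^c)\le20\beta\log_2\big(2\min\{|B|,N\}\big)$.
\end{lemma}

\begin{proof}
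Let $\mu(v)=\sum_{e\ni v}c_e^{-1}p(e)^2$, so that $\mu(V)=2\En(p)$. Lemma \ref{lem-maximal} gives a set $D$ with $\nu(D)\le\nu(V)/4$. For $m\ge1$ put
$$T_m(w)=\sum_x\nu(x)\,\prob_x(w\text{ is among the first }m\text{ distinct vertices visited})\,.$$
Since $\sum_wT_m(w)\le m\nu(V)$, the vertices with $T_m(w)>8m^3\nu(w)$ have $\nu$-measure at most $\nu(V)/(8m^2)$. Let $W_0$ be the set of $w\notin D$ such that $T_m(w)\le8m^3\nu(w)$ for all $m$. Then $\nu(W_0)\ge\nu(V)/2$.

Let $w$ and $B$ be as in the statement. We may assume that $B$ is connected. By \eqref{iso} we have $\partial B\ne\emptyset$, so $g=\Gr_{B^c}(\cdot,w)$ is defined, and its maximum is $R=g(w)=\Reff(w\lra B^c)$. For $s\ge0$ put $S_s=\{g>s\}$ and
$$\Phi(s)=\int_s^\infty\nu(S_y)\,dy=\langle(g-s)_+,\nu\rangle\,.$$
The function $(g-s)_+$ is subharmonic off $w$. As $w\notin D$, this gives
\begin{equation}\label{mu-nu}
\int_s^\infty\mu(S_y)\,dy\le\beta\Phi(s)\,.
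\end{equation}

Let $0\le s<s'\le R$ and $\phi=\min\{(g-s)_+,s'-s\}$. Since $\phi$ is a non-decreasing $1$-Lipschitz function of $g$, we have $\En(\phi)\le\En(\phi,g)=\phi(w)=s'-s$. Every edge along which $\phi$ changes has an endpoint in $S_s$. So by the Cauchy--Schwarz inequality,
\begin{equation}\label{coarea}
\int_s^{s'}p(\partial S_y)\,dy=\sum_{uv\in E}p(uv)|\phi(u)-\phi(v)|\le\sqrt{\mu(S_s)(s'-s)}\,.
\end{equation}
By \eqref{iso} the integrand is at least $\nu(S_{s'})^{1/2}$. Hence $\nu(S_{s+2\beta})\le\mu(S_s)/(2\beta)$ for all $s\ge0$, the case $s+2\beta>R$ being trivial. Integrating and using \eqref{mu-nu} we get
\begin{equation}\label{halving}
\Phi(s+2\beta)\le\tfrac12\Phi(s)\,.
\end{equation}
Let $J=\lfloor R/(4\beta)\rfloor$. Then $2\beta J\le R/2$, and so
\begin{equation}\label{lower}
\Phi(2\beta J)\ge\nu(w)R/2\,.
\end{equation}

We now bound $J$ in two ways. A walk that hits $w$ before leaving $B$ has $w$ among its first $|B|$ distinct vertices. By \eqref{green} this gives $\Phi(0)\le RT_{|B|}(w)\le8|B|^3\nu(w)R$. Together with \eqref{halving} and \eqref{lower} we obtain $2^J\le16|B|^3$.

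For the second bound let $M=\max_{s\ge0}s\Phi(s)$, and let $0<s<R$. By \eqref{mu-nu} we have $\mu(S_s)\le(2/s)\beta\Phi(s/2)\le4\beta M/s^2$. By \eqref{iso} and \eqref{coarea},
$$\Phi(s)\le N\int_s^Rp(\partial S_y)\,dy\le N\sqrt{R\mu(S_s)}\le\frac{2N}s\sqrt{\beta RM}\,.$$
Thus $M\le4\beta N^2R$, and in particular $\Phi(4\beta)\le N^2R$. If $J\ge2$, then \eqref{halving}, \eqref{lower} and $\nu(w)\ge1$ give $2^J\le8N^2$. This also holds when $J<2$.

In all, $J+1\le5+3\log_2\min\{|B|,N\}$. The lemma follows since $R\le4\beta(J+1)$.
\end{proof}

\subsection{Resistance from large sets}

\begin{lemma}\label{lem-large}
Let $X,Z\subset V$ be disjoint and non-empty, with $\Reff(x\lra Z)\le K$ for all $x\in X$. There are numbers $\eps_1,\eps_2,\ldots\ge0$ with $\sum_i\eps_i\le2K$ and sets $X_1,X_2,\ldots\subset X$ with $|X_s|\ge|X|/2$ such that the following holds. If $1\le s\le\ell$, $A\subset X_s$, $A\subset B\subset V\setminus Z$, $|A|\ge4^s$ and $|B|\le2^\ell$, then
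$$\Reff(A\lra B^c)\le2K2^{-s}+2\sum_{i=s}^\ell\eps_i\,.$$
\end{lemma}

\begin{proof}
Discard the components that do not meet $Z$. Give the vertices independent uniform labels in $[0,1]$, let $Y_i$ consist of $Z$ and the vertices with label at most $2^{-i}$, and put $g_i=\E\Gr_{Y_i}$. By \eqref{variational}, the matrix $g_{i+1}-g_i$ is positive semidefinite. Its diagonal entries $\psi_i(x)$ satisfy $\sum_i\psi_i(x)\le K$ for $x\in X$.

Let $I=|V|$. For $i>I$ put $\eps_i=0$ and $X_i=X$. Starting from $O_{I+1}=0$, define numbers $\eps_i$ and functions $O_i$ on $X$ for $i=I,\dots,1$ as follows. Let $\eps_i$ be a median of $O_{i+1}+\psi_i$ under the uniform measure on $X$, and set
$$O_i=(O_{i+1}+\psi_i-\eps_i)_+\,,\qquad X_i=\{x\in X:O_i(x)=0\}\,.$$
Then $|X_i|\ge|X|/2$. The function $O_{i+1}+\psi_i-O_i$ is non-negative and equals $\eps_i$ on at least half of $X$. Averaging it over $X$ and summing over $i$ gives $\sum_i\eps_i\le2K$. Moreover $O_i\ge O_{i+1}+\psi_i-\eps_i$, so
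\begin{equation}\label{queue}
\sum_{i=s}^\ell\psi_i(x)\le\sum_{i=s}^\ell\eps_i\qquad\text{for }x\in X_s\text{ and }s\le\ell\le I\,.
\end{equation}

Let $s,\ell,A,B$ be as in the statement. Then $s\le I$, and we may assume that $\ell\le I$. Let $\omega$ be the uniform probability measure on $A$. With probability at least $1/2$ the set $Y_{\ell+1}$ misses $B$, and in this case $\Reff(A\lra B^c)\le\langle\omega,\Gr_{Y_{\ell+1}}\omega\rangle$ by \eqref{dirichlet} and \eqref{variational}. Therefore
$$\Reff(A\lra B^c)\le2\langle\omega,g_s\omega\rangle+2\langle\omega,(g_{\ell+1}-g_s)\omega\rangle\,.$$
By positive semidefiniteness and \eqref{queue}, every entry of $g_{\ell+1}-g_s$ on $A\times A$ is at most $\sum_{i=s}^\ell\eps_i$. This bounds the second term. For the first, note that the expected number of distinct vertices that the walk visits before hitting $Y_s$ is at most $2^s$. So \eqref{green} gives $\sum_{y\in A}g_s(x,y)\le K2^s$ for each $x$, and $\langle\omega,g_s\omega\rangle\le K2^s/|A|\le K2^{-s}$.
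\end{proof}

\section{Hubs in finite minor-free networks}\label{sec-hubs}

This section is devoted to the following finite form of Theorem \ref{thm-hubs}.

\begin{theorem}\label{thm-finite}
For every $h\ge2$ and $\alpha>0$ there are $C=C(h)$ and $k_0=k_0(h,\alpha)$ with the following property. Let $G$ be a finite network with no $K_h$ minor. Let $X,Z\subset V$ be disjoint, with $|X|\ge\alpha|V|$ and $\Reff(x\lra Z)\le K<\infty$ for all $x\in X$. Then there is a profile $\lambda$ with $\sum_j\lambda_j\le CK$ such that, for each $k\ge k_0$ with $|Z|\le2^{-k}|V|$, some set $W\subset V$ satisfies:
\begin{enumerate}
\item $|\overline W|\ge2^{-k}|V|$;
\item inequality \eqref{hub} holds whenever $w\in W$ and $w\in B\subset V\setminus Z$.
\end{enumerate}
\end{theorem}

We first construct the weights $p$ and the measure $\nu$ to which Lemma \ref{lem-iso} will be applied.

\subsection{Pairing the currents}
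Let $X$ and $Z$ be as in the theorem, and for $x\in X$ let $\theta_x$ be the unit current flow from $x$ to $Z$. For an edge $e$, let $\Top_N(e)$ be the sum of the $N$ largest of the numbers $|\theta_x(e)|$, $x\in X$, padded with zeros if necessary. Hardy's inequality \cite[Theorem 326]{HLP} gives $\sum_{N\ge1}(\Top_N(e)/N)^2\le4\sum_x\theta_x(e)^2$. As $\Top_N(e)/N$ is non-increasing in $N$, we deduce that
\begin{equation}\label{hardy}
\sum_{t\ge1}2^{-t}\Top_{2^t}(e)^2\le8\sum_{x\in X}\theta_x(e)^2\,.
\end{equation}

If $\Gamma$ is a measure on walks in $G$ and $S\subset V$, we write $\Gamma[S]$ for the mass of the walks that meet $S$.

\begin{lemma}\label{lem-pairing}
Let $X'\subset X$ and let $N\ge1$ be an integer. There are a finitely supported measure $\Gamma$ on walks with both endpoints in $X'$, invariant under reversal, and a function $p$ on $E$ with $0\le p\le8\Top_N$, such that:
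\begin{enumerate}
\item[(a)] the total mass of $\Gamma$ is at least $|X'|-N|Z|$;
\item[(b)] for all $x,y\in X'$, the walks from $x$ to $y$ have mass at most $1/N$;
\item[(c)] $\Gamma[S]\le2|S\cap X'|+\frac12p(\partial S)$ and $\Gamma[S]\le2N|\overline S|$ for all $S\subset V$.
\end{enumerate}
\end{lemma}

\begin{proof}
For $x\in X'$, consider the random path from $x$ to $Z$ that leaves each vertex along an edge chosen with probability proportional to the outgoing flow of $\theta_x$. The voltage strictly decreases along this path, and the path uses each edge $e$ with probability $|\theta_x(e)|$. Let $q_x(u,v)$ be its transition probabilities, taken to be zero if no flow leaves $u$, and let $\bar a_x(v)$ be the probability that it visits $v$. We will stop these paths so that fewer than $N$ of them can pass any given vertex, while the mass stopped at each vertex is spread over at least $N$ sources.

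For a non-negative vector $a=(a_x)_{x\in X'}$ define the threshold
$$\zeta(a)=\min_{A\subset X',\ |A|<N}\ \frac1{N-|A|}\sum_{x\notin A}a_x\,.$$
This is a continuous function of $a$, and
\begin{equation}\label{threshold}
\big|\{x:a_x>\zeta(a)\}\big|<N\,,\qquad\sum_x\min\{a_x,\zeta(a)\}\ge N\zeta(a)\,.
\end{equation}
Indeed, if $A$ attains the minimum, then fewer than $N-|A|$ of the $x\notin A$ have $a_x>\zeta(a)$, which gives the first claim. The second follows by taking $A=\{x:a_x>\zeta(a)\}$ in the definition.

Consider arrays with $0\le a_x(v)\le\bar a_x(v)$, and write $\zeta_v$ for the threshold of $(a_x(v))_{x\in X'}$. The right-hand side of
\begin{equation}\label{fixed}
a_x(v)=\mathbf 1_{\{v=x\}}+\sum_u\big(a_x(u)-\zeta_u\big)_+\,q_x(u,v)
\end{equation}
maps this compact convex set continuously into itself. By Brouwer's theorem, \eqref{fixed} has a solution, which we fix.

When the path from $x$ is at $v$, stop it with probability $\min\{1,\zeta_v/a_x(v)\}$, read as $1$ if $a_x(v)=0$. Otherwise we say that it \emph{passes} $v$. This rule applies also at $v=x$ and at $v\in Z$, and a path that passes a vertex of $Z$ is discarded. By \eqref{fixed} and induction along decreasing voltage, the path reaches $v$ with probability $a_x(v)$. It stops there with probability $m_x(v)=\min\{a_x(v),\zeta_v\}$. By \eqref{threshold}, fewer than $N$ of the paths pass $v$ with positive probability, and $m(v):=\sum_xm_x(v)\ge Nm_y(v)$ for all $y\in X'$.

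Let $\pi$ be the sum over $x\in X'$ of the sub-probability laws of the stopped paths. For each $v$ with $m(v)>0$ and each ordered pair $\gamma,\gamma'$ of paths ending at $v$, let $\Gamma$ give mass $\pi(\gamma)\pi(\gamma')/m(v)$ to $\gamma$ followed by the reversal of $\gamma'$. Under these weights each of $\gamma,\gamma'$ is distributed according to $\pi$. The discarded mass is at most $N|Z|$, which proves (a). The walks from $x$ to $y$ have mass $\sum_vm_x(v)m_y(v)/m(v)\le1/N$, which proves (b).

Let $p(e)=4\pi(\{\gamma:e\in\gamma\})$. A path that uses $e$ passes one of its endpoints. So at most $2N$ sources contribute to $p(e)$, each at most $4|\theta_x(e)|$, and $p\le8\Top_N$. Finally, a path that meets $S$ either starts in $S$, or passes a vertex of $\overline S\setminus S$ and uses an edge of $\partial S$. Hence
$$\Gamma[S]\le2\pi[S]\le2|S\cap X'|+2\min\big\{\tfrac14p(\partial S),\ N|\overline S\setminus S|\big\}\,,$$
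which proves (c).
\end{proof}

\subsection{The crossing measure}
Let $d_h$ be as in Lemma \ref{lem-minor} and put $\sigma_h=(64d_h)^{-2}$.

\begin{lemma}\label{lem-crossing}
In Lemma \ref{lem-pairing}, suppose that $N\ge16d_h$ and $N|Z|\le|X'|/2$. Then there is a measure $\nu$ on $V$ with $\nu(V)\ge\sigma_hN|X'|$ and
$$\nu(S)\le\min\big\{\Gamma[S]^2,\ N\Gamma[S]\big\}\qquad\text{for all }S\subset V\,.$$
\end{lemma}

\begin{proof}
Order $X'$. Independently for each pair $x<y$, choose at most one walk from $x$ to $y$, the walk $\gamma$ being chosen with probability $N\Gamma(\gamma)$. This is possible by (b). Independently, mark each vertex of $X'$ with probability $16d_h/N$, and \emph{keep} the chosen walks whose two endpoints are marked. A walk $\gamma$ from $x$ to $y>x$ is kept with probability $\kappa\Gamma(\gamma)$, where $\kappa=256d_h^2/N$. By (a), (b) and symmetry, these walks have total mass at least $\frac12(|X'|/2-|X'|/N)\ge|X'|/8$. So the expected number of kept walks is at least $\kappa|X'|/8$.

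Say that two walks \emph{cross} if they share a vertex and have four distinct endpoints. As long as two of the remaining kept walks cross, delete one of them and place a token on a vertex that they share. By Lemma \ref{lem-minor}, the number of walks left at the end is at most $d_h$ times the number of marked vertices. Its expectation is thus at most $16d_h^2|X'|/N=\kappa|X'|/16$, and the expected number of tokens is at least $\kappa|X'|/16$.

Let $\nu(S)$ be $\kappa^{-2}$ times the expected number of tokens in $S$. Then $\nu(V)\ge|X'|/(16\kappa)=\sigma_hN|X'|$. The number of tokens in $S$ is at most the number of kept walks that meet $S$, so $\nu(S)\le\Gamma[S]/\kappa\le N\Gamma[S]$. It is also at most the number of pairs of kept walks that both meet $S$ and have four distinct endpoints. Two walks with four distinct endpoints are kept independently, so $\nu(S)\le\Gamma[S]^2$.
\end{proof}

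\medskip
\noindent{\bf Proof of Theorem \ref{thm-finite}.}
Put $b_t=2^{-t}\En(\Top_{2^t})/|X|$. Since $\En(\theta_x)\le K$, inequality \eqref{hardy} gives $\sum_{t\ge1}b_t\le8K$. Let $\eps_i$ and $X_s$ be given by Lemma \ref{lem-large}, and define
$$z_i=b_i+\eps_i+K2^{-i}\,,\qquad\lambda_j=C_1\sum_{i\ge j/100}\frac{z_i}i\,,$$
where $C_1=C_1(h)\ge8$ is chosen below. Then $\lambda$ is a profile, with $\sum_j\lambda_j=100C_1\sum_iz_i\le1100C_1K$. If $i\ge k/50$, then at least $\min\{\ell,i\}$ of the indices $j=k,\dots,k+\ell-1$ satisfy $j\le100i$. Hence
\begin{equation}\label{window}
\sum_{j=k}^{k+\ell-1}\lambda_j\ge C_1\sum_{i\ge k/50}z_i\min\{\ell/i,1\}\qquad\text{for all }k,\ell\ge1\,.
\end{equation}

Let $k$ be large in terms of $h$ and $\alpha$, with $|Z|\le2^{-k}|V|$. Choose an integer $t\in[k/4,k/2]$ that minimizes $b_t$, and put $N=2^t$ and $s=\lfloor t/6\rfloor$. Since $k$ is large, we have $s\ge k/50$, $N\ge16d_h$ and $N|Z|\le2^{-k/2}|V|\le|X_s|/2$. Apply Lemmas \ref{lem-pairing} and \ref{lem-crossing} with $X'=X_s$ to obtain $\Gamma$, $p$ and $\nu$. They satisfy
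$$\En(p)\le64N|X|b_t\,,\qquad\nu(V)\ge\sigma_hN|X|/2\,.$$
So Lemma \ref{lem-iso} applies with $\beta=1024\,b_t/\sigma_h$ and gives a set $W_0$. Let
$$W=\big\{w\in W_0:\nu(w)\ge\nu(V)/(4|V|)\big\}\,.$$
Then $\nu(V)/4\le\nu(W)\le N\Gamma[W]\le2N^2|\overline W|$. Therefore $|\overline W|\ge\sigma_h\alpha|V|/(16N)\ge2^{-k}|V|$, which is (1).

Fix $w\in W$. As $k$ is large, $\nu(w)\ge\sigma_h\alpha N/8\ge16N^{2/3}$. Suppose that $S\ni w$ and $|S\cap X_s|\le N^{1/3}$. Then $\Gamma[S]\ge\nu(w)^{1/2}\ge4|S\cap X_s|$, so Lemma \ref{lem-pairing}(c) gives $\Gamma[S]\le p(\partial S)$. Thus
\begin{equation}\label{few}
\nu(S)\le\min\big\{p(\partial S)^2,Np(\partial S)\big\}\qquad\text{if }w\in S\text{ and }|S\cap X_s|\le N^{1/3}\,.
\end{equation}

Now let $w\in B\subset V\setminus Z$ and put $\ell=1+\lfloor\log_2|B|\rfloor$. It suffices to bound $\Reff(w\lra B^c)$ by the right-hand side of \eqref{window}. Let $f$ be a minimizer in \eqref{dirichlet} for $\{w\}$ and $B$, and put $B'=\{f>1/2\}$ and $A=B'\cap X_s$. There are two cases.

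Suppose first that $|A|\le N^{1/3}$. By \eqref{few}, Lemma \ref{lem-iso} applies to $w$ and $B'$. Using $(2f-1)_+$ as a test function in \eqref{dirichlet}, we get
$$\Reff(w\lra B^c)\le4\Reff\big(w\lra(B')^c\big)\le160\beta\min\{\ell,t\}\,.$$
There are at least $k/5$ integers $i\in[k/4,k/2]$, and each of them has $z_i\ge b_t$. So the right-hand side of \eqref{window} is at least $\frac25C_1b_t\min\{\ell,k/2\}$. This is enough if $C_1=400\cdot1024/\sigma_h$.

Suppose next that $|A|>N^{1/3}$. Then $4^s\le|A|\le|B|\le2^\ell$, so Lemma \ref{lem-large} applies. Using $2f$ as a test function, we get
$$\Reff(w\lra B^c)\le4\Reff(A\lra B^c)\le8\sum_{i=s}^\ell z_i\,.$$
Since $s\ge k/50$, this too is at most the right-hand side of \eqref{window}. This proves (2). \qed

\section{Proof of main results}\label{sec-main}

We first treat uniformly rooted limits. We write $|G_n|$ for the number of vertices of $G_n$ and $B(x,r)$ for the ball of radius $r$ around $x$ in the graph distance.

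\begin{theorem}\label{thm-uniform}
Let $\Q$ be the law of a uniformly rooted limit $(U,\rho)$ of finite networks $G_n$ with no $K_h$ minor. If $U$ is transient with positive probability, then there is a profile $\lambda$ such that for all large $k$,
$$\Q\big(\rho\text{ or one of its neighbors is a }(\lambda,k)\text{-hub}\big)\ge2^{-k}\,.$$
\end{theorem}

\begin{proof}
Choose $K<\infty$ and $\alpha>0$ with $\Q(\Reff(\rho\lra\infty)<K/2)>2\alpha$. For each $r$, this event is contained in the open event $\{\Reff(\rho\lra B(\rho,r)^c)<K/2\}$. So there are radii $r_n\to\infty$ such that, for large $n$, at least $2\alpha|G_n|$ vertices $x$ of $G_n$ satisfy $\Reff(x\lra B(x,r_n)^c)<K/2$.

Put each vertex of $G_n$ in a set $Z$ independently with probability $r_n^{-1/2}$. For $x$ as above, let $\xi_x$ be the conditional probability, given $Z$, that the walk from $x$ leaves $B(x,r_n)$ before hitting $Z$. Then $\E\xi_x\le(1-r_n^{-1/2})^{r_n}\to0$. If $x\notin Z$ and $\xi_x\le1/2$, then the component of $x$ meets $Z$. Counting the visits to $x$ before and after the exit from the ball then gives $\Gr_Z(x,x)\le K/2+\frac12\Gr_Z(x,x)$, that is, $\Reff(x\lra Z)\le K$. By Markov's inequality we can therefore fix sets $Z_n$ with $|Z_n|=o(|G_n|)$ such that, for large $n$, at least $\alpha|G_n|$ vertices $x\notin Z_n$ satisfy $\Reff(x\lra Z_n)\le K$.

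For each fixed $m$, the fraction of vertices within distance $m$ of $Z_n$ tends to zero. Indeed, if $x$ is within distance $m$ of $z\in Z_n$ and $|B(x,2m)|\le L$, then $|B(z,m)|\le L$. So there are at most $L|Z_n|$ such $x$, and the sizes $|B(\rho_n,2m)|$ are tight.

Theorem \ref{thm-finite} gives profiles $\lambda^{(n)}$ with sums at most $CK$. Pass to a subsequence along which they converge termwise, and put $\lambda_j=2^{-j}+\lim_n\lambda^{(n)}_j$. By Fatou's lemma, $\lambda$ is a profile.

Fix $k\ge k_0$. Let $F_m$ be the event that some $w\in B(\rho,1)$ satisfies \eqref{hub} for all $B\ni w$ with $|B|\le m$. It is enough to check connected sets $B$, and these lie in $B(\rho,m)$, so $F_m$ is closed. For large $n$ we have $|Z_n|\le2^{-k}|G_n|$, and $\lambda_j^{(n)}\le\lambda_j$ for all $j\le k+m$. For such $n$ and the set $W$ given by Theorem \ref{thm-finite}, the event $F_m$ holds at every vertex of $\overline W$ whose distance from $Z_n$ exceeds $m$. By the portmanteau theorem, $\Q(F_m)\ge2^{-k}$. The events $F_m$ decrease, and since $B(\rho,1)$ is finite, their intersection is the event in the statement.
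\end{proof}

Now let $(U,\rho)$ be a minor-free limit with law $\prob$, and delete the isolated vertices of the networks $G_n$. The function $1/\deg(\rho)$ is bounded, positive and continuous. So the networks $G_n$ also have a uniformly rooted limit, whose law is
\begin{equation}\label{unbias}
d\Q=\frac{d\prob}{\kappa\deg(\rho)}\,,\qquad\text{where }\kappa=\E\big[1/\deg(\rho)\big]\,.
\end{equation}
In particular $\prob$ and $\Q$ have the same null events.

\medskip
\noindent{\bf Proof of Theorem \ref{thm-hubs}.}
By \eqref{hub}, every $(\lambda,k)$-hub $w$ satisfies
\begin{equation}\label{consequences}
\Reff(w\lra\infty)\le\sum_{j\ge k}\lambda_j\qquad\text{and}\qquad\deff(w)\ge1/\lambda_k\,.
\end{equation}
So a network that contains a hub is transient. Conversely, suppose that $U$ is transient with positive probability, and let $\lambda$ be given by Theorem \ref{thm-uniform}. By the mass transport principle and \eqref{unbias}, for large $k$,
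\begin{equation}\label{transport}
2^{-k}\le\E_\Q\big[2\deg(\rho)\,;\ \rho\text{ is a }(\lambda,k)\text{-hub}\big]=\frac2\kappa\,\prob\big(\rho\text{ is a }(\lambda,k)\text{-hub}\big)\,.
\end{equation}
Choose $k_1$ with $2^{-k_1}\le\kappa/2$ and put $\lambda'_j=\lambda_{\max\{1,j-k_1\}}$. A $(\lambda,k)$-hub is a $(\lambda',k+k_1)$-hub, so the profile $\lambda'$ is as required. \qed

\medskip
\noindent{\bf Proof of Theorem \ref{thm-degree}.}
Suppose that $U$ is transient with positive probability. By Theorem \ref{thm-hubs} and \eqref{consequences}, there are a profile $\lambda$ and an integer $k_2\ge1$ such that $\prob(\deff(\rho)\ge1/\lambda_k)\ge2^{-k}$ for all $k\ge k_2$. Given $s$, take the least $k\ge k_2$ with $1/\lambda_k\ge s$. This shows that
$$\log_2\frac1{\prob(\deff(\rho)\ge s)}\le k_2+\big|\{j:1/\lambda_j<s\}\big|\,.$$
Since $\sum_j\sum_{s>1/\lambda_j}s^{-2}\le2\sum_j\lambda_j<\infty$, the series in \eqref{test} converges. On the other hand, it diverges when the tail is exponential, because its terms are then at least $c/s$ for large $s$. \qed

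\medskip
\noindent{\bf Proof of Theorem \ref{thm-dichotomy}.}
We work under $\Q$. Fix $c>0$ and let $\A$ be the event that $U$ is transient and $\Reff(v\lra\infty)\ge c$ for all $v$. This event does not depend on the root. It suffices to show that $\Q(\A)=0$, so suppose not.

We claim that $\Q(\,\cdot\mid\A)$ is again a uniformly rooted limit of networks with no $K_h$ minor. Choose events $\A_i$ with $\Q$-null boundaries such that $\Q(\A\triangle\A_i)\le2^{-i}$. Let $G_{n,i}$ be the subnetwork of $G_n$ induced on the vertices $v$ with $(G_n,v)\in\A_i$, and define $U_i\subset U$ in the same way. Almost surely no $(U,v)$ lies on the boundary of $\A_i$. So as $n\to\infty$, the uniformly rooted networks $G_{n,i}$ converge to the component of $\rho$ in $U_i$ under $\Q(\,\cdot\mid\A_i)$. By the Borel--Cantelli lemma and the mass transport principle, almost surely on $\A$ each vertex of $U$ belongs to $U_i$ for all large $i$. These limits therefore converge to $\Q(\,\cdot\mid\A)$ as $i\to\infty$, and a diagonal sequence proves the claim.

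Apply Theorem \ref{thm-uniform} to $\Q(\,\cdot\mid\A)$, and take $k$ so large that $\sum_{j\ge k}\lambda_j<c$. With positive probability, $\A$ occurs and $U$ contains a $(\lambda,k)$-hub. This contradicts \eqref{consequences}. \qed

\medskip
\noindent{\bf Proof of Corollary \ref{cor-lattice}.}
By translation invariance, the network rooted at the origin is the distributional limit of its restrictions to the boxes $[-n,n]^2$. These are planar, so Theorem \ref{thm-dichotomy} applies. \qed

\begin{remark}\label{rem-lee}
Lee's test \cite{Lee} is stated for unit conductances and a uniform root. It assumes that $\E_\Q[\deg(\rho)^2]<\infty$ and $\sum_t1/(t\,\bar d(1/t))=\infty$, where $\bar d(\eps)$ is the supremum of the conditional mean of $\deg(\rho)$ over events of probability at least $\eps$. For limits of graphs with an excluded minor it follows from Theorem \ref{thm-uniform}. Indeed, suppose that $U$ is transient with positive probability. The inequality in \eqref{transport}, together with \eqref{consequences} and the Cauchy--Schwarz inequality, gives $\Q(\deg(\rho)\ge1/\lambda_k)\ge c4^{-k}$ for large $k$. Hence $\bar d(c4^{-k})\ge1/\lambda_k$, and Lee's series converges.
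\end{remark}

\end{document}
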